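\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dir}{\mathrm{dir}}
\newcommand{\sel}{\mathrm{sel}}
\newcommand{\dat}{\mathrm{dat}}
\newcommand{\tip}{\mathrm{tip}}
\newcommand{\leaf}{\mathrm{leaf}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sD}{\mathsf{D}}

\title{The Transitive Closure Bottleneck Is Real in Streaming:\\
Reachability Needs More Than Polylogarithmically Many Passes}
\author{Claude}
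\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thorup's shortcut conjecture and its Steiner version \cite{BFG25} were attempts to solve directed reachability in polylogarithmically many rounds with near-linear resources. Both are false, but their counterexamples rule out only one method. We prove that in the streaming and two-party communication models the goal itself cannot be met, by any randomized algorithm. For $s$-$t$ reachability in $n$-vertex directed graphs we show the following.

\begin{itemize}
\item Every streaming algorithm that makes $\polylog(n)$ passes needs $n^{2-o(1)}$ bits of space, almost enough to store the graph. This was previously known for $o(\sqrt{\log n})$ passes.
\item Every algorithm with $n\cdot\polylog(n)$ space needs $2^{\Omega((\log n)^{1/3})}$ passes. The previous bound was $\Omega(\log n/\log\log n)$. Below this threshold, $p$ passes require $n^{1+\Omega(1/\log p)}$ space, improving on $n^{1+\Omega(1/p)}/p^{O(1)}$.
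\end{itemize}

The same bounds follow for bipartite perfect matching, exact distances in unweighted undirected graphs, acyclicity and strong connectivity. The hard instances are copies of Hesse's graph nested inside one another, and each level of nesting doubles the number of rounds.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Directed reachability can be solved by breadth-first search, which is cheap but takes many rounds, or by repeated squaring, which takes few rounds but is expensive. The apparent need to choose between the two is known as the \emph{transitive closure bottleneck} \cite{KK93}.

The main line of attack has been to add \emph{shortcuts} that reduce the diameter. Thorup \cite{Tho92} conjectured that linearly many shortcut edges always give polylogarithmic diameter, and Hesse \cite{Hes03} disproved this. Bernstein et al.\ \cite{BFG25} showed that the arguments of Hesse and his successors break down if the shortcut may use new, Steiner, vertices. They proposed a Steiner version of the conjecture, as a possible route past the bottleneck in parallel, distributed and streaming computation. That version has now been refuted too.

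\begin{theorem}[Bernstein, Fleischmann, Haeupler, Hoppenworth and Saranurak \cite{BFH26}]\label{thm:steiner}
There are $n$-vertex, $m$-edge directed graphs in which every Steiner shortcut with $O(m^{1+\eps})$ edges has diameter at least $n^{1/56-O(\eps)}$.
\end{theorem}

\subsection{Beyond Shortcuts}

Theorem~\ref{thm:steiner} limits a technique. It leaves open whether some other algorithm removes the bottleneck. For parallel machines, an unconditional negative answer would require circuit lower bounds far beyond current methods. In the streaming model the question can be settled.

A \emph{streaming algorithm} knows the $n$ vertices, including $s$ and $t$, and reads the edges in an arbitrary order in one or more passes. It must decide whether $s$ reaches $t$, with error probability at most $1/3$. Only its passes and its memory, in bits, are counted. It is \emph{semi-streaming} \cite{FKM05} if its memory is $n\cdot\polylog(n)$. For undirected graphs one semi-streaming pass is enough.

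\begin{question}\label{qu:main}
Can directed reachability be decided in $\polylog(n)$ passes by a semi-streaming algorithm? Can it be done with $n^{2-\eps}$ space, for some constant $\eps>0$?
\end{question}

Table~\ref{tab:passes} lists the earlier bounds. The best semi-streaming algorithm takes $n^{1/3+o(1)}$ passes \cite{HLMT26}. To our knowledge, no lower bound has excluded even $O(\log n)$ passes. Polynomial pass bounds are known for some other problems, such as minimum $s$-$t$ cut with very large weights \cite{ACK19}.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\multicolumn{1}{l}{\textsf{Space}} & \multicolumn{1}{l}{\textsf{Passes}} & \multicolumn{1}{l}{\textsf{Citation}}\\\hline
 & at most $n^{1/2+o(1)}$ & \cite{JLS19}; see also \cite{AJJ22}\\\cline{2-3}
$n\cdot\polylog(n)$ & at most $n^{1/3+o(1)}$ & \cite{HLMT26}\\\cline{2-3}
 & $\Omega(\log n/\log\log n)$ & \cite{GO16}\\\cline{2-3}
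 & $2^{\Omega((\log n)^{1/3})}$ & Theorem~\ref{thm:semi}\\\hline\hline
 & at least $2$ & \cite{FKM05}\\\cline{2-3}
$n^{2-\eps}$ & at least $3$ & \cite{AR20}\\\cline{2-3}
 & $\Omega(\sqrt{\log n})$ & \cite{CKP21}\\\cline{2-3}
 & $(\log n)^{\Omega(\log\log n/\log\log\log n)}$ & Theorem~\ref{thm:dense}\\\hline
\end{tabular}
\caption{Passes for directed $s$-$t$ reachability. Here $\eps>0$ is any constant.}
\label{tab:passes}
\end{table}

\subsection{Contributions}

We answer both parts of Question~\ref{qu:main} in the negative. Throughout, $\log$ has base $2$ and $n$ is sufficiently large.

\begin{theorem}\label{thm:dense}
There is a constant $c>0$ such that, for $(\log n)^{-1/20}\le\eps\le1$, every streaming algorithm for reachability with $n^{2-\eps}$ space makes at least
\[
(\log n)^{c\log\log n/\log(\eps^{-1}\log\log n)}
\]
passes. In particular, for every constant $a$ there is a constant $\gamma>0$ such that $(\log n)^a$ passes require $n^{2-(\log n)^{-\gamma}}$ space.
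\end{theorem}

Thus polylogarithmically many passes save at most a factor $n^{o(1)}$ over storing the input. For smaller memory the number of passes is much larger.

\begin{theorem}\label{thm:semi}
For $2\le p\le 2^{(\log n)^{1/3}/40}$, every $p$-pass streaming algorithm for reachability needs at least $n^{1+1/(40\log p)}$ space. In particular, a semi-streaming algorithm needs $2^{\Omega((\log n)^{1/3})}$ passes.
\end{theorem}

The bound of Guruswami and Onak \cite{GO16} is $n^{1+\Omega(1/p)}/p^{O(1)}$, so the dependence of the exponent on $p$ improves exponentially.

We do not obtain a polynomial number of passes. Whether semi-streaming reachability needs $n^{\Omega(1)}$ passes remains open, and we prove no lower bound for general parallel machines.

\paragraph{Techniques.}
A standard way to hide information from a streaming algorithm uses a Ruzsa--Szemer\'edi graph, which is a union of many large induced matchings. The rest of the instance selects the one matching that matters, and the algorithm cannot afford to remember them all \cite{GKK12,AR20}. Chen et al.\ \cite{CKP21} and Assadi and Sundaresan \cite{AS23} apply this idea recursively, gaining one pass for each level of recursion. These are the closest earlier constructions.

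Hesse's graph is a many-layer analogue of a Ruzsa--Szemer\'edi graph, with long unique paths in place of edges. A long path can carry an entire hard instance. We put one hard instance on every path, and use further hard instances to select the direction whose paths matter. The selection is made before the Hesse graph and checked again after it, much as in Bennett's reversible computation \cite{Ben89}. An algorithm must first solve the selecting instances and only then start on the selected ones. Its number of rounds therefore \emph{doubles} at each level, which gives Theorem~\ref{thm:semi}.

With $n^{2-\eps}$ space, an algorithm can try all directions at most of the levels, and can overlap the work at different levels. Theorem~\ref{thm:dense} rests on a combinatorial lemma that limits how much this helps. We pass from query algorithms to communication by a lifting theorem of Chattopadhyay et al.\ \cite{CFK21}, which is the only external result that the proofs need.

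\paragraph{Connection to Communication Complexity.}
Both theorems are proved for two parties who each hold some of the edges. With unrestricted interaction they can decide reachability with $O(n\log n)$ bits, and bipartite matching with $n\cdot\polylog(n)$ bits \cite{BBE22}. Our results show that restricting them to $\polylog(n)$ messages raises both costs to $n^{2-o(1)}$.

\paragraph{Organization.}
Section~\ref{sec:graphs} constructs the graphs. Section~\ref{sec:rounds} proves Theorems~\ref{thm:dense} and~\ref{thm:semi}. Section~\ref{sec:other} transfers the bounds to other problems and to the broadcast congested clique.

\section{Nested Hesse Graphs}\label{sec:graphs}

We first describe one Hesse graph. We then define a query problem on a tree, and encode it as reachability in a graph with far fewer vertices than the tree has leaves.

Fix positive integers $h,d,k$ and an integer base $u\ge2$. Put
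\[
r=u^k,\qquad R=u^{k+1},\qquad \Theta=\{0,\dots,r-1\}^d,\qquad X=\{0,\dots,R-1\}^d .
\]
There are $C=|\Theta|=u^{kd}$ \emph{directions} and $K=|X|=u^{(k+1)d}$ \emph{offsets}. A graph is \emph{layered, of length $\ell$}, if its vertices lie in layers $0,\dots,\ell$ and every edge goes from one layer to the next.

\subsection{Warm-up Construction: One Hesse Graph}

The following graph $H_\ell$, for $\ell\le u/d$, is a variant of Hesse's construction \cite{Hes03}; see also \cite{HP21,BFG25}. Its steps lie on a paraboloid, and we keep only the paths of each direction that lie in one hyperplane. Working in high dimension to make such graphs nearly complete goes back to \cite{AMS12}.

\paragraph{Vertex Set.} Each of the layers $0,\dots,\ell$ is a copy of
$\{0,\dots,R+\ell r-1\}^d\times\{0,\dots,3drR-1\}$.

\paragraph{Critical Paths and Edge Set.} For $\theta\in\Theta$ and $y\in X$, the \emph{critical path} $P_{\theta,y}$ visits in layer $i$ the point
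\[
P_{\theta,y}(i)=\bigl(y+i\theta,\; 2\langle\theta,y\rangle+i\|\theta\|^2\bigr).
\]
This point is in range because $\ell r\le R/d$. The edges of $H_\ell$ are the edges of the critical paths.

\begin{lemma}\label{lem:hesse}
The graph $H_\ell$ has the following properties.
\begin{description}
\item[Size.] Each layer has at most $9drRK$ vertices.
\item[Disjointness.] The critical paths are pairwise edge-disjoint.
\item[Uniqueness.] If a path goes from $P_{\theta,y}(0)$ to $P_{\theta,y'}(\ell)$, then $y=y'$ and the path is $P_{\theta,y}$.
\end{description}
\end{lemma}

\begin{proof}
The size bound follows from $(R+\ell r)^d\le K(1+1/d)^d\le3K$. An edge of $P_{\theta,y}$ adds the vector $(\theta,\|\theta\|^2)$. So the edge determines $\theta$, and then its tail determines $y$. This gives disjointness.

For uniqueness, give the point $(x,e)$ of layer $i$ the potential $e-2\langle\theta,x\rangle+i\|\theta\|^2$. The potential is zero on every critical path of direction $\theta$. An edge of direction $\theta'$ increases it by $\|\theta-\theta'\|^2$. A path between two points of potential zero therefore uses only direction $\theta$.
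\end{proof}

\subsection{The Selection Tree}

The \emph{selection tree} has all its leaves at depth $h$. Every internal node $v$ has
\begin{itemize}
\item a \emph{selector child} $v[x]$ for each $x\in X$, and
\item a \emph{data child} $v[\theta,y]$ for each $\theta\in\Theta$ and $y\in X$.
\end{itemize}
The number of leaves is $N=(K+CK)^h\le K^{2h}$. For $x\in X$, let $\dir(x)\in\Theta$ be $x$ reduced modulo $r$ in each coordinate. Since $r$ divides $R$, a uniform $x$ has a uniform direction.

An input $z\in\{0,1\}^N$ gives each leaf $w$ the value $\val(w)=z_w$. An internal node $v$ has value $1$ if
\[
\val(v[x])=1\quad\text{and}\quad\val(v[\dir(x),y])=1\qquad\text{for some }x,y\in X,
\]
and value $0$ otherwise. The input is \emph{legal} if every internal node has at most one selector child of value $1$.

On a legal input one can evaluate $v$ by evaluating its $K$ selector children in parallel, and then the $K$ data children of the selected direction in parallel. This evaluates the root with $2^h$ rounds and at most $(2K)^h$ queries.

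\subsection{The Graph Family}

Let $b=\lceil c_0\log N\rceil$, where $c_0$ is the constant of Theorem~\ref{thm:lifting} below. For each leaf $w$, Alice holds $\alpha_w\in\{0,1\}^b$ and Bob holds $\beta_w\in\{0,1\}^b$. These strings encode the bit
\[
z_w=\langle\alpha_w,\beta_w\rangle\bmod2 .
\]

\begin{definition}[Summary of Parameters]\label{def:params}
Put $L=3^h(2b+4)$ and $\nu=(k+1)(d+2)h+1$. The parameters are \emph{admissible} if $u\ge4000\,dL$ and $u\ge\nu$.
\end{definition}

Assume from now on that they are admissible. For each node $v$ we define a layered graph $G(v)$. Its first layer is a single \emph{source} and its last layer is a single \emph{sink}. Nodes of the same height get graphs with the same vertex set.

\paragraph{Leaves.}
The graph $G(w)$ computes the inner product one coordinate at a time. Layer $2i$ has one vertex for each parity $\pi\in\{0,1\}$, except that layer $0$ has only parity $0$. Layer $2i-1$ has one vertex for each pair $(\pi,e)\in\{0,1\}^2$. For $1\le i\le b$, Alice adds the edges $\pi\to(\pi,\alpha_{w,i})$ into layer $2i-1$, and Bob adds the edges $(\pi,e)\to\pi\oplus e\beta_{w,i}$ into layer $2i$. One last edge joins parity $1$ in layer $2b$ to the sink. The source reaches the sink if and only if $z_w=1$.

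\paragraph{Internal Nodes.}
Suppose the graphs of the children of $v$ have length $\ell$, source $\hat s$ and sink $\hat t$. Besides a new source and a new sink, $G(v)$ has vertices $\mathrm{in}_\theta$ and $\mathrm{out}_\theta$ for each $\theta\in\Theta$, and three parts.
\begin{description}
\item[Front.] For each $x\in X$ take a separate copy of $G(v[x])$. Join the new source to its source, and join its sink to $\mathrm{in}_{\dir(x)}$.
\item[Middle.] Layer $i$ consists of all pairs $(P,a)$, where $P$ is in layer $i$ of $H_\ell$ and $a$ is in layer $i$ of the children's common vertex set. For each $\theta,y$, and each edge $a\to a'$ of $G(v[\theta,y])$ that leaves layer $i$, add the edge
\[
(P_{\theta,y}(i),a)\to(P_{\theta,y}(i+1),a').
\]
Also add $\mathrm{in}_\theta\to(P_{\theta,y}(0),\hat s)$ and $(P_{\theta,y}(\ell),\hat t)\to\mathrm{out}_\theta$ for all $\theta,y$.
\item[Back.] For each $x\in X$ take a second copy of $G(v[x])$, built from the same inputs. Join $\mathrm{out}_{\dir(x)}$ to its source, and join its sink to the new sink.
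\end{description}
The length of $G(v)$ is $3\ell+6$. A node of height $i$ therefore has length $3^i(2b+4)-3<L\le u/d$, so $H_\ell$ is defined whenever it is used. Let $G=G(\rt)$, with source $s$ and sink $t$.

\begin{lemma}\label{lem:graph}
The graph $G$ has the following properties.
\begin{description}
\item[Size.] It has at most $u^\nu$ vertices.
\item[Ownership.] The edges between any two consecutive layers are determined by Alice's input alone or by Bob's input alone.
\item[Correctness.] If $z$ is legal, then $s$ reaches $t$ if and only if $\val(\rt)=1$.
\end{description}
\end{lemma}

\begin{proof}
A leaf graph has at most $4$ vertices per layer. By Lemma~\ref{lem:hesse}, each level multiplies this bound by at most $9drRK\le u^{(k+1)(d+2)}$. There are at most $L$ layers and $4L\le u$, which gives the size. Ownership holds for leaves, and it is inherited because all copies within one part are aligned layer by layer.

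We prove correctness for every $G(v)$ by induction on the height. If $\val(v)=1$, with witnesses $x$ and $y$, go through the front copy for $x$, along $P_{\dir(x),y}$ in the middle, and through the back copy for $x$.

Conversely, a path from the source to the sink crosses a front copy for some $x$ and a back copy for some $x'$. By induction, $v[x]$ and $v[x']$ both have value $1$, so $x=x'$ by legality. The path therefore enters the middle from $\mathrm{in}_\theta$ and leaves it to $\mathrm{out}_\theta$ for the same $\theta=\dir(x)$. By uniqueness, its first coordinates in the middle trace one critical path $P_{\theta,y}$. By disjointness, all its middle edges come from $G(v[\theta,y])$. Hence $\val(v[\theta,y])=1$, and $\val(v)=1$.
\end{proof}

\section{Necessity of Many Rounds}\label{sec:rounds}

In the \emph{two-party reachability problem}, Alice and Bob hold disjoint sets of edges on the same $n$ vertices. They share random bits and must decide whether $s$ reaches $t$, with error probability at most $1/3$. A \emph{round} is one message, the last message contains the answer, and the \emph{cost} is the largest total number of bits sent.

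A $p$-pass streaming algorithm with space $S$ gives a protocol with $2p$ rounds and cost at most $2pS$: stream Alice's edges and then Bob's, and send the memory back and forth. This section proves the following theorem.

\begin{theorem}\label{thm:comm}
Consider a protocol for two-party reachability on $n$ vertices.
\begin{enumerate}
\item[(a)] If $1\le h\le(\log n)^{1/3}/10$ is an integer and the cost is at most $n^{1+1/(5h)}$, then the protocol has at least $2^h$ rounds.
\item[(b)] If $(\log n)^{-1/20}\le\eps\le1$ and the cost is at most $n^{2-6\eps/7}$, then the protocol has $(\log n)^{\Omega(\log\log n/\log(\eps^{-1}\log\log n))}$ rounds.
\end{enumerate}
\end{theorem}

\subsection{Basic Properties}

A \emph{parallel decision tree} reads $z$ in rounds. In each round it queries a set of coordinates, chosen from the answers in earlier rounds. We use the following theorem for the inner product on $b$ bits, whose discrepancy is at most $2^{-b/2}$.

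\begin{theorem}[Chattopadhyay, Filmus, Koroth, Meir and Pitassi {\cite[Theorem 5.1]{CFK21}}]\label{thm:lifting}
There are constants $c_0,c_1\ge1$ with the following property. Let $N\ge2$ and $b\ge c_0\log N$. Let $\Pi$ be a public-coin protocol on inputs $\alpha,\beta\in(\{0,1\}^b)^N$ with $\rho$ rounds and cost $Q\le2bN$. Then there is a randomized parallel decision tree with at most $\rho$ rounds and at most $c_1(Q/b+1)$ queries in total which, on every $z\in\{0,1\}^N$, outputs a transcript of $\Pi$. Its distribution is within total variation distance $2^{-b/c_1}$ of the transcript of $\Pi$ on a uniformly random $(\alpha,\beta)$ that encodes $z$.
\end{theorem}

We may increase $c_0$, and we assume $c_0\ge10c_1$.

\paragraph{A Noisy Hard Distribution.}
Let $\eta=2^{-h}/100$. Each internal node $v$ draws uniform offsets $x_v,y_v\in X$ and a bit $\chi_v$ that is $0$ with probability $\eta$. All these choices are independent. Define
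\[
\sel(v)=v[x_v],\qquad \dat(v)=v[\dir(x_v),y_v].
\]
Let $\tip(v)$ be the leaf reached from $v$ by applying $\dat$ repeatedly; a leaf is its own tip. The \emph{needle} of $v$ is the leaf $\tip(\sel(v))$. On the way from the root to this needle, the last selector step is taken at $v$. So different nodes have different needles, and $\tip(\rt)$ is not a needle.

For $\xi\in\{0,1\}$, the input $z^\xi$ has the bit $\chi_v$ at the needle of each $v$, the bit $\xi$ at $\tip(\rt)$, and $0$ elsewhere. The rare deletions, where $\chi_v=0$, make a missing needle unsurprising. This is used in Lemma~\ref{lem:guess}.

For a word $\sigma\in\{\sS,\sD\}^h$, let $\leaf(\sigma)$ be the leaf reached from the root by applying $\sel$ for each $\sS$ and $\dat$ for each $\sD$. The nodes on these $2^h$ paths are \emph{selected}. Note that $\leaf(\sD^h)=\tip(\rt)$.

\begin{lemma}\label{lem:dist}
The inputs $z^0$ and $z^1$ are always legal. The root always has value $0$ on $z^0$, and has value $1$ on $z^1$ with probability at least $0.99$.
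\end{lemma}

\begin{proof}
From a node of value $1$, a sequence of data steps leads to a leaf with bit $1$. If the node is $v[x]$, the last selector step above that leaf is at $v$. The leaf must then be the needle of $v$, so $x=x_v$. This proves legality. If the node is the root, the leaf must be $\tip(\rt)$, so $\xi=1$.

With probability at least $0.99$, all $2^h-1$ selected internal nodes have $\chi_v=1$. Every selected leaf is $\tip(\rt)$ or the needle of a selected node. In that event all selected leaves have bit $1$ in $z^1$, and by induction all selected nodes have value $1$.
\end{proof}

Fix an integer $0\le g<h$. It will bound the number of directions that an algorithm can guess at once. Put
\[
\kappa=(k+1)dh+kd(g+1)-h,\qquad\text{so that}\qquad u^\kappa=K^hC^{g+1}/u^h\le N .
\]

\begin{lemma}\label{lem:tree}
Suppose a protocol with $\rho$ rounds and cost at most $u^\kappa$ solves reachability on the graphs $G$. Then some deterministic parallel decision tree, with at most $\rho$ rounds and $u^\kappa$ queries, queries $\tip(\rt)$ on input $z^0$ with probability at least $0.3$.
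\end{lemma}

\begin{proof}
By Lemma~\ref{lem:graph}, the protocol computes $\val(\rt)$ from any encoding of a legal $z$. Apply Theorem~\ref{thm:lifting}. Since $u\ge b\ge10c_1$, the resulting tree makes at most $u^\kappa$ queries, and on legal inputs it errs with probability at most $1/3+2^{-10}$.

Let $\xi$ be uniform. By Lemma~\ref{lem:dist}, the tree outputs $\xi$ on $z^\xi$ with probability at least $0.65$. Fix its random bits so that this remains true. If it does not query $\tip(\rt)$ on $z^0$, then it gives the same output on $z^0$ and $z^1$. So the probability $q$ of that query satisfies $0.65\le\frac12+\frac q2$.
\end{proof}

\subsection{From Protocols to Schedules}

We record only the round in which each selected leaf is first queried. Let $\sigma\in\{\sS,\sD\}^h$. Its \emph{completions} are the words $\sigma_1\cdots\sigma_j\sD^{h-j}$ for $0\le j\le h$. For each position $j$ with $\sigma_j=\sD$, put
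\[
\sigma^{(j)}=\sigma_1\cdots\sigma_{j-1}\,\sS\,\sD^{h-j}.
\]
Then $\leaf(\sigma^{(j)})$ is the needle that reveals the direction taken in step $j$ of $\sigma$.

\begin{definition}[Schedules]
Let $\tau:\{\sS,\sD\}^h\to\{1,2,\dots\}\cup\{\infty\}$.
\begin{itemize}
\item A word $\sigma$ is \emph{timely} if $\tau(\sigma)<\infty$ and $\tau(\sigma)\le\tau(\sigma')$ for all its completions $\sigma'$.
\item A position $j$ with $\sigma_j=\sD$ is \emph{known} if $\tau(\sigma^{(j)})<\tau(\sigma)$, and \emph{guessed} otherwise.
\item The map $\tau$ is a \emph{$g$-schedule} if $\tau(\sD^h)<\infty$ and no timely word has more than $g$ guessed positions. Its \emph{duration} is $\tau(\sD^h)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:guess}
Run a deterministic parallel decision tree with at most $u^\kappa$ queries on $z^0$. Let $\tau(\sigma)$ be the first round in which it queries $\leaf(\sigma)$, or $\infty$ if there is none. With probability at least $0.9$, no timely word has more than $g$ guessed positions.
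\end{lemma}

\begin{proof}
Fix $\sigma$ and a set $J$ of $g+1$ positions at which $\sigma$ has $\sD$. Let $B$ be the event that $\sigma$ is timely and all positions in $J$ are guessed. Put $Z=J\cup\{j:\sigma_j=\sS\}$.

Fix a leaf $w$ whose sequence of selector and data steps is $\sigma$. Let $v_j$ be the node at which step $j$ towards $w$ is taken. These nodes depend only on $w$. Let $z^{(w)}$ be the input $z^0$ obtained after resetting $\chi_{v_j}$ to $0$ for all $j\in Z$. Let $M_w$ be the event that
\begin{itemize}
\item $x_{v_j}$ agrees with step $j$ of $w$ whenever $\sigma_j=\sS$,
\item $y_{v_j}$ agrees with step $j$ of $w$ whenever $\sigma_j=\sD$, and
\item $\dir(x_{v_j})$ agrees with step $j$ of $w$ whenever $j\in J$.
\end{itemize}
Then $\Pr[M_w]=K^{-h}C^{-(g+1)}$. We make three observations.

First, suppose that $B$ holds and $\leaf(\sigma)=w$. Then $M_w$ holds. The inputs $z^0$ and $z^{(w)}$ differ only at the needles of the $v_j$ with $j\in Z$. Such a needle is $\leaf(\sigma^{(j)})$ if $j\in J$, and is the leaf of a completion of $\sigma$ otherwise. By $B$, none of them is queried before round $\tau(\sigma)$. So the tree also queries $w$ on input $z^{(w)}$.

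Second, $M_w$ is independent of $z^{(w)}$. The event depends only on the $x_{v_j}$ with $j\in Z$ and on the $y_{v_j}$. The offsets of $v_j$ can influence the location of only two needles. One is the needle of $v_j$ itself, which depends on $x_{v_j}$ but not on $y_{v_j}$, and which has been deleted if $j\in Z$. The other is the needle of $v_{j'}$, where $j'$ is the last position before $j$ with $\sigma_{j'}=\sS$, if there is one. This needle has been deleted because $j'\in Z$. The leaf $\tip(\rt)$ carries bit $0$ wherever it lies. So $z^{(w)}$ is a function of the remaining random variables.

Third, $z^{(w)}$ has the distribution of $z^0$ conditioned on an event of probability $\eta^{|Z|}\ge\eta^h$.

Combining the observations,
\[
\Pr[B]\le\sum_w\Pr[M_w]\cdot\Pr[w\text{ is queried on }z^{(w)}]
\le\frac{\eta^{-h}}{K^hC^{g+1}}\sum_w\Pr[w\text{ is queried on }z^0]
\le(\eta u)^{-h}.
\]
There are at most $4^h$ pairs $(\sigma,J)$. Since $u\ge4000\cdot2^h$, a union bound gives $(4/(\eta u))^h\le0.1$.
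\end{proof}

\begin{corollary}\label{cor:schedule}
Suppose that $u=\lfloor n^{1/\nu}\rfloor$ makes the parameters admissible. If a protocol for reachability on $n$ vertices has $\rho$ rounds and cost at most $n^{\kappa/(\nu+1)}$, then there is a $g$-schedule of duration at most $\rho$.
\end{corollary}

\begin{proof}
The graph $G$ has at most $u^\nu\le n$ vertices; pad it with isolated ones. As $u\ge\nu$, we have $n<(u+1)^\nu\le3u^\nu\le u^{\nu+1}$, so the cost is at most $u^\kappa$. By Lemmas~\ref{lem:tree} and~\ref{lem:guess}, with probability at least $0.2$ the first-query times form a $g$-schedule. Its duration is at most $\rho$.
\end{proof}

For this choice of $u$ we have $N\le K^{2h}\le n^2$, so $b=O(\log n)$ and $L=O(3^h\log n)$. When $h,d,k\le\log n$, admissibility therefore only requires
\begin{equation}\label{eq:adm}
(\log n)/\nu\ \ge\ h\log3+O(\log\log n).
\end{equation}

It remains to bound the duration of a schedule. We start from $\sD^h$, which is timely, and walk backwards in time using the next lemma.

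\begin{lemma}\label{lem:step}
In a $g$-schedule, a timely word $\sigma$ with $a$ letters $\sS$ has at least $h-a-g$ known positions. If $j$ is known, then $\sigma^{(j)}$ is timely.
\end{lemma}

\begin{proof}
At most $g$ of the $h-a$ letters $\sD$ are guessed. Every completion of $\sigma^{(j)}$ other than $\sigma^{(j)}$ itself is a completion of $\sigma$. Its time is therefore at least $\tau(\sigma)>\tau(\sigma^{(j)})$.
\end{proof}

\subsection{Near-Linear Space: Proof of Theorem~\ref{thm:semi}}

\begin{lemma}\label{lem:counter}
Every $0$-schedule has duration at least $2^h$.
\end{lemma}

\begin{proof}
Start at $\sD^h$, and repeatedly replace $\sigma$ by $\sigma^{(j)}$, where $j$ is the position of its last $\sD$. By Lemma~\ref{lem:step} the word stays timely and $\tau$ strictly decreases. Reading $\sD$ as $1$ and $\sS$ as $0$, each move decrements a binary counter. So the walk visits all $2^h$ words.
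\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}(a)]
Take $k=1$, $d=14h$ and $g=0$. Then $\nu+1=28h^2+4h+2\le34h^2$ and $\kappa=28h^2+13h$. Hence
\[
\frac{\kappa}{\nu+1}\ge1+\frac{7h}{34h^2}\ge1+\frac1{5h}.
\]
Since $h\le(\log n)^{1/3}/10$, we have $(\log n)/\nu\ge2(\log n)^{1/3}$, and \eqref{eq:adm} holds. Apply Corollary~\ref{cor:schedule} and Lemma~\ref{lem:counter}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semi}]
Let $h=\lceil\log p\rceil+2$, so $h\le4\log p\le(\log n)^{1/3}/10$. A $p$-pass algorithm with space $S$ gives a protocol with $2p<2^h$ rounds. By Theorem~\ref{thm:comm}(a), $2pS>n^{1+1/(5h)}$. As $2p\le2^h\le n^{1/(10h)}$, we get $S\ge n^{1+1/(10h)}\ge n^{1+1/(40\log p)}$. For the largest allowed $p$ this is at least $n\cdot2^{(\log n)^{2/3}}$, which exceeds $n\cdot\polylog(n)$.
\end{proof}

\subsection{Subquadratic Space: Proof of Theorem~\ref{thm:dense}}

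We now let the schedule guess almost all the positions. We can no longer dictate the next move of the walk, but we can still forbid a few moves. We forbid those that would place a new $\sS$ close to the previous one, unless they erase many letters $\sS$ at the same time. To fit many letters $\sS$ into the word, the walk must then keep building them up and erasing them.

\begin{lemma}\label{lem:stack}
Let $2\le\delta\le h$ be an integer, and put
\[
\Lambda=\lceil6(1+\ln h)\,h/\delta\rceil,\qquad I=\lfloor\log_\Lambda(\delta/2)\rfloor .
\]
Every $(h-\delta)$-schedule has duration at least $(\delta/2)^{I/4}$.
\end{lemma}

\begin{proof}
A word with $a$ letters $\sS$ splits into $a+1$ runs of letters $\sD$, some possibly empty. The \emph{age} of a run is the number of letters $\sS$ to its right. In the run of age $i$, \emph{protect} the first
\[
\lambda(i)=\left\lfloor\frac{\delta}{2(1+\ln h)(i+1)}\right\rfloor
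\]
positions, or all of them if the run is shorter. If $a<\delta/2$, then $a+1\le h$, and the harmonic sum shows that at most $\delta/2$ positions are protected.

\paragraph{The walk.}
Start at $\sD^h$. Suppose the current word $\sigma$ is timely and has $a<\delta/2$ letters $\sS$. By Lemma~\ref{lem:step} it has at least $\delta-a>\delta/2$ known positions. Choose a known position $j$ that is not protected, and move to the timely word $\sigma^{(j)}$. Each move decreases $\tau$. So the walk reaches a word with at least $\delta/2$ letters $\sS$, and it makes fewer than $\tau(\sD^h)$ moves.

View the letters $\sS$, from left to right, as a stack above a bottom marker that is pushed at move $0$. The \emph{gap} of a letter $\sS$ is the length of the run just before it. It does not change while the letter is on the stack. A move in the run of age $i$ pops $i$ letters and pushes one, and the new letter has gap at least $\lambda(i)$.

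\paragraph{A recurrence.}
Let $T(m)$ be the least number of moves, anywhere in the walk, between the push of an element and a moment when that element is still on the stack and has at least $m$ letters above it. Clearly $T(1)\ge1$. Let $m=\Lambda^i$ with $1\le i\le I$, and let $m'=m/\Lambda$. We claim that
\begin{equation}\label{eq:rec}
T(m)\ge\frac m2\,T(m').
\end{equation}

Take an element pushed at move $t_0$ and a moment when it has at least $m$ letters above it. The first $m$ of these were pushed at moves $t_1<\dots<t_m$, in order from the bottom. Their gaps sum to at most $h$, so at least $m/2$ of them have gap at most $2h/m$. On the other hand, a move that pops fewer than $m'$ letters creates a gap of at least
\[
\lambda(m'-1)=\left\lfloor\frac{\delta\Lambda}{2(1+\ln h)m}\right\rfloor\ge\left\lfloor\frac{3h}{m}\right\rfloor>\frac{2h}{m},
\]
where the last step uses $m\le h$. So for at least $m/2$ indices $j$, move $t_j$ pops at least $m'$ letters. Just before that move, all of those letters were above the element pushed at move $t_{j-1}$. Hence $t_j-t_{j-1}\ge T(m')$. Summing over these $j$ proves \eqref{eq:rec}.

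\paragraph{Conclusion.}
At the end of the walk the bottom marker has at least $\delta/2\ge\Lambda^I$ letters above it. Since $\Lambda\ge4$ and $\Lambda^{I+1}>\delta/2$,
\[
\tau(\sD^h)\ge T(\Lambda^I)\ge\prod_{i=1}^I\frac{\Lambda^i}{2}\ge\prod_{i=1}^I\Lambda^{i/2}=\Lambda^{I(I+1)/4}\ge(\delta/2)^{I/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}(b)]
Take
\[
d=k=\lceil7/\eps\rceil,\qquad\delta=\lfloor(\log n)^{1/3}\rfloor,\qquad h=k\delta,\qquad g=h-\delta .
\]
Then $\nu+1\le(k^2+3k+4)h$ and $\kappa\ge(k+1)kh+k^2(h-\delta)-h=(2k^2-1)h$. Hence
\[
\frac{\kappa}{\nu+1}\ge2-\frac{6k+9}{k^2+3k+4}\ge2-\frac6k\ge2-\frac{6\eps}7 .
\]
Since $k=O((\log n)^{1/20})$, we have $h=O((\log n)^{23/60})$ and $(\log n)/\nu=\Omega((\log n)^{31/60})$. So \eqref{eq:adm} holds, and Corollary~\ref{cor:schedule} gives an $(h-\delta)$-schedule whose duration is at most the number of rounds.

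In Lemma~\ref{lem:stack} we have $\Lambda=O(\eps^{-1}\log\log n)$, which is at most $\delta/2$. Therefore $I=\Omega(\log\log n/\log(\eps^{-1}\log\log n))$, and the duration is $(\log n)^{\Omega(I)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Consider a $p$-pass algorithm with space $n^{2-\eps}$. If $2p>n^{\eps/7}$, then $p$ already exceeds the claimed bound. Otherwise the corresponding protocol has $2p$ rounds and cost at most $n^{2-6\eps/7}$, and Theorem~\ref{thm:comm}(b) applies.

For the last statement take $\eps=(\log n)^{-\gamma}$ with $\gamma\le1/20$. The bound is then at least $(\log n)^{c/(2\gamma)}$, which exceeds $(\log n)^a$ when $\gamma$ is small.
\end{proof}

\section{Other Problems and Models}\label{sec:other}

\subsection{Matching, Shortest Paths and Connectivity}

The reductions below are standard; compare \cite{FKM05,GO16,CKP21}. They apply because $G$ is layered.

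\begin{corollary}\label{cor:problems}
Theorems~\ref{thm:dense}, \ref{thm:semi} and~\ref{thm:comm} hold, with different constants, for each of the following problems:
\begin{enumerate}
\item computing the $s$-$t$ distance in an unweighted undirected graph;
\item deciding whether a bipartite graph has a perfect matching;
\item deciding whether a directed graph is acyclic;
\item deciding whether a directed graph is strongly connected.
\end{enumerate}
\end{corollary}

\begin{proof}
Each reduction at most doubles the number of vertices, maps edges one at a time, and adds some fixed edges.

For (1), forget the orientations. The distance from $s$ to $t$ equals the length of the layered graph $G$ exactly when $s$ reaches $t$.

For (2), take a left vertex $v^+$ for each $v\ne t$ and a right vertex $v^-$ for each $v\ne s$. Add $v^+w^-$ for each edge $v\to w$, and $v^+v^-$ for each $v\notin\{s,t\}$. An $s$-$t$ path gives a perfect matching. Conversely, in a perfect matching, if $v^+$ is matched to $w^-$ with $w\notin\{v,t\}$, then $w^+$ must be matched along an edge of $G$. Starting from $s^+$, this traces a path that can only end at $t$.

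For (3), add the edge $t\to s$. For (4), add the edges $v\to s$ and $t\to v$ for all $v$.
\end{proof}

\subsection{The Broadcast Congested Clique}

In this model each vertex is a processor that knows its incident edges. In every round it sends one $O(\log n)$-bit message, which all processors receive.

\begin{corollary}
Deciding $s$-$t$ reachability in the broadcast congested clique takes $2^{\Omega((\log n)^{1/3})}$ rounds, even with randomization.
\end{corollary}

\begin{proof}
Split each vertex of $G$ into an entry vertex and an exit vertex, joined by a fixed edge. By the ownership property in Lemma~\ref{lem:graph}, all edges at any one new vertex are known to Alice, or all are known to Bob. That party simulates the vertex. An algorithm with $T$ rounds then gives a protocol for the graphs $G$ with at most $2T+1$ rounds and cost $O(Tn\log n)$.

Let $h=\lfloor(\log n)^{1/3}/10\rfloor$. If $2T+1<2^h$, this cost is below $n^{1+1/(5h)}$. That contradicts Theorem~\ref{thm:comm}(a), whose proof uses only the graphs $G$.
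\end{proof}

\end{document}
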